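\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CF}{\mathcal F}
\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\CO}{\mathcal O}
\newcommand{\CH}{\mathcal H}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\HQ}{\operatorname{HQ}}

\begin{document}

\title[Periodic orbits in generic families]{Infinitely many periodic orbits
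at every parameter of a generic Hamiltonian family}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Hamiltonian diffeomorphisms of a complex projective space or
Grassmannian with finitely many periodic orbits form a set of infinite
codimension: in a $C^\infty$-generic family with any finite number of
parameters, \emph{every} member has infinitely many periodic orbits. The same
is true for all closed $2n$-dimensional symplectic manifolds with minimal
Chern number at least $n$, and for a broad class of monotone manifolds. The
main step is a local result on the creation of periodic orbits near a
homologically essential periodic point with irrational mean index. It holds on
any closed manifold and requires no non-degeneracy, non-resonance or twist
condition.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
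The subject of this paper is how exceptional it is for a Hamiltonian
diffeomorphism to have only finitely many periodic orbits. On many closed
symplectic manifolds this never happens, by the known cases of the Conley
conjecture. On complex projective spaces and Grassmannians it does happen, and
Ginzburg and G\"urel proved in \cite{GG:generic} that such maps form a meager
set. Their theorem was extended to many other manifolds by Sugimoto \cite{Su}
and by Bai, Shelukhin, Wilkins and Xu \cite{BSWX}.

These results concern a single generic map. They leave room for the exceptional
maps to form, say, a hypersurface, which a generic path would have to cross. We
prove that, on projective spaces and Grassmannians among other manifolds, the
exceptional maps are missed by a generic family with an arbitrary finite number
of parameters. Thus their codimension is infinite. We are not aware of an
earlier result of this kind in dimensions greater than two.

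The earlier methods do not reach this far. The relations between actions and
mean indices from \cite{GG:ai,GK}, on which \cite{GG:generic} is based, amount
to finitely many conditions. The Birkhoff--Moser theorem \cite{Mo}, used in
\cite{BSWX,Su}, requires non-resonance and twist. In a family with many
parameters, resonances and degenerate periodic points cannot be avoided, and at
some parameters all fixed points may be degenerate.

Our argument has a global part and a local part. Floer theory shows that a map
with finitely many periodic orbits has a homologically essential periodic point
with irrational mean index. Near such a point, the whole family commutes up to
high order with a circle action of non-zero Maslov index, and a small
perturbation makes this symmetry exact. Going once around the circle shifts the
grading of the local Floer homology. This is possible only if new periodic
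orbits appear along the way.

\begin{Remark}[Smoothness]
All maps and families are $C^\infty$-smooth. Closeness of two families always
includes the derivatives with respect to the parameters.
\end{Remark}

\subsection{Periodic orbits in generic families}
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. The
\emph{minimal Chern number} $N$ is the positive generator of
$\langle c_1(M),\pi_2(M)\rangle$, with $N=\infty$ if this group is zero. We
call $M$ \emph{monotone} if $[\omega]=\lambda c_1(M)\neq0$ on $\pi_2(M)$ with
$\lambda>0$. Homology is taken over a field $\F$. The choice matters only in
Theorem~\ref{thm:monotone}, and elsewhere one can take $\F=\Q$.

For $\varphi\in\Ham(M,\omega)$, let $\Per(\varphi)$ be the set of points lying
on contractible periodic orbits, of any period, of a one-periodic Hamiltonian
generating $\varphi$. Only these points are counted in our theorems. A periodic
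orbit is \emph{strongly non-degenerate} if no eigenvalue of its linearized
return map is a root of unity.

Let $S$ be a closed manifold. A \emph{family} is a smooth map
$S\times M\to M$, $(s,z)\mapsto\varphi_s(z)$, with every $\varphi_s$
Hamiltonian. We denote the space of families, with the $C^\infty$-topology, by
$C^\infty(S,\Ham)$. It is a Baire space, since $\Ham(M,\omega)$ is closed in
the identity component of the symplectomorphism group \cite{On}.

\begin{Theorem}
\label{thm:N}
Assume that $N\geq n$, and let $S$ be a closed manifold of any dimension. Then
there is a residual set of families in $C^\infty(S,\Ham)$ such that, for
\emph{every} $s\in S$, the map $\varphi_s$ has infinitely many strongly
non-degenerate periodic orbits.
\end{Theorem}

When $S$ is a point and $N\geq n+1$, this is \cite[Theorem 1.2]{GG:generic}.

\begin{Example}
The theorem applies to $\CP^n$, to complex quadrics, and to $S^2\times S^2$
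with arbitrary areas of the factors. Each of these manifolds carries
Hamiltonian diffeomorphisms with finitely many periodic orbits, namely generic
elements of Hamiltonian torus actions. On $\CP^n$ there are also many examples
of Anosov--Katok type \cite{AK,LRS}. So the exceptional set is non-empty, and
infinite codimension is the strongest possible statement about its codimension.
\end{Example}

For smaller $N$ we use the quantum homology $\HQ_*(M)$ and its product $*$.

\begin{Theorem}
\label{thm:monotone}
Assume that $M$ is monotone and that some class $u\in H_{2n-e}(M;\F)$ with
$0<e<2N$ is not nilpotent in $\HQ_*(M)$. Then the conclusion of
Theorem~\ref{thm:N} holds.
\end{Theorem}

\begin{Example}
\label{ex:monotone}
The hypothesis is satisfied in the following cases.
\begin{itemize}
\item $M$ is monotone, $N\geq2$, and the even quantum homology is semisimple.
Indeed, then no non-zero class of degree $2n-2$ is nilpotent. This covers
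Grassmannians, and monotone products $\CP^{n_1}\times\dots\times\CP^{n_k}$ with
$\gcd(n_1+1,\dots,n_k+1)\geq2$.
\item $M$ is monotone and meets the assumptions of
\cite[Theorem 1.4(ii)]{GG:generic}. Each of conditions (a) and (b) there
provides an invertible class of codegree less than $2N$.
\item $M$ is the product of a manifold as in Theorem~\ref{thm:monotone} and a
symplectically aspherical one.
\end{itemize}
\end{Example}

In the semisimple case, a theorem of Shelukhin \cite{Sh} turns ``residual''
into ``open and dense'' and gives a growth rate. Let $\CO$ be the set of
$\varphi\in\Ham(M,\omega)$ such that some iterate of $\varphi$ has more than
$\dim H_*(M;\Q)$ non-degenerate contractible fixed points. This set is
$C^1$-open.

\begin{Corollary}
\label{cor:open}
Assume that $M$ is monotone, $N\geq2$, and the even quantum homology over $\Q$
is semisimple; for instance, $M$ is $\CP^n$ or a Grassmannian. Then, for every
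$S$, the families contained in $\CO$ form an open and dense subset of
$C^\infty(S,\Ham)$. Every member of such a family has at least $cT/\log T$
periodic orbits of period at most $T$, for some $c>0$ and all large $T$.
Moreover, the inclusion $\CO\hookrightarrow\Ham(M,\omega)$ is a weak homotopy
equivalence.
\end{Corollary}

The generic growth of the number of periodic orbits on $\CP^n$ is the subject
of the closing remark of \cite{GG:generic}. The corollary gives a lower bound
at all parameters of a generic family.

\subsection{Periodic orbits near a point with irrational mean index}
We call $x\in\Per(\varphi)$ \emph{essential} if, for some period $k$, it is an
isolated fixed point of $\varphi^k$ with non-zero local Floer homology. We call
$x$ \emph{irrational} if its mean index $\Delta$ is irrational; see \cite{SZ}
for the definition. Irrationality does not depend on the period or on the
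capping. Denote by $\CU_m$ the interior, in the $C^1$-topology, of the set of
$\varphi\in\Ham(M,\omega)$ with $\#\Per(\varphi)\geq m$.

The next theorem is the main step. It places no restriction on $M$.

\begin{Theorem}
\label{thm:local}
Let $\varphi\in\Ham(M,\omega)$ have an essential irrational periodic point. Fix
integers $d\geq0$ and $r\geq5$. Then $\varphi$ has a $C^5$-open neighborhood
$\CW$ with the following property. Let $\varphi_s$ be a family over a
$d$-dimensional manifold $S$, and let $K\subset S$ be a closed coordinate ball
such that $\varphi_s\in\CW$ for $s\in K$. Then there are families
$\tilde\varphi_s$, arbitrarily $C^r$-close to $\varphi_s$, such that
$\tilde\varphi_s\in\CU_m$ for all $s\in K$ and all $m$.
\end{Theorem}

The point is that $\CW$ does not shrink with the size of the perturbation.
Otherwise the perturbations for different parameters could not be combined. The
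assumptions on $M$ enter only through the following result.

\begin{Proposition}
\label{prop:irrational}
Let $M$ be as in Theorem~\ref{thm:N} or Theorem~\ref{thm:monotone}. If
$\Per(\varphi)$ is finite, then $\varphi$ has an essential irrational periodic
point.
\end{Proposition}

We conjecture that Theorem~\ref{thm:N} holds for every closed symplectic
manifold, but we do not prove this. What is missing is described in
Section~\ref{sec:discussion}.

\section{Proofs and remarks}

\subsection{Preliminaries}
\label{sec:prelim}
We grade Floer homology so that a small non-degenerate maximum has degree $n$.
We use the following standard properties of local Floer homology; see
\cite{GG:gap}.
\begin{itemize}
\item[(LF1)] The local Floer homology $\HF_*(\bar x)$ of an isolated capped
orbit is finite-dimensional and supported in
$[\Delta(\bar x)-n,\Delta(\bar x)+n]$. Inverting the Hamiltonian flow changes
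the signs of the degrees and of the mean index.
\item[(LF2)] Let $x$ be the only fixed point of $F$ in a small closed ball
centered at $x$. Let $F'$ be sufficiently $C^2$-close to $F$, with finitely
many fixed points in this ball. If the local Floer homology of $x$ is non-zero,
then so is that of one of these points. If there is just one such point, its
local Floer homology is isomorphic to that of $x$, with the same grading for
nearby isotopies.
\item[(LF3)] Composing the isotopy with a loop of linear symplectic maps of
Maslov index $\nu$, fixing the point, shifts the grading by $\pm2\nu$.
\end{itemize}
To obtain (LF2) from the definition, compute the local Floer homology of $x$
with a small non-degenerate perturbation of $F'$ and filter by the action.

We also need Weinstein's persistence theorem \cite{We} in the following form.
\begin{itemize}
\item[(W)] Let $g$ be a symplectic embedding of a ball into $\C^n$. Let $C$ be
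a point or a circle of fixed points of $g^b$, with $\ker(Dg^b-\id)=TC$ along
$C$. If $g'$ is symplectic and sufficiently $C^1$-close to $g$, then $(g')^b$
has a fixed point near $C$.
\end{itemize}

A symplectic map $g$ of a ball in $\C^n$ which is $C^1$-close to the identity
has a generating function $Q$, unique up to a constant, defined by
\[
g(z)-z=\sqrt{-1}\,\nabla Q\big((z+g(z))/2\big).
\]
We write $g=g_Q$ and call $(z+g(z))/2$ the \emph{midpoint} of $z$. For a
unitary map $\gamma$ we have $\gamma^{-1}g_Q\gamma=g_{Q\circ\gamma}$.

Finally, we need an equivariant version of the Kupka--Smale theorem for
families; cf.\ \cite{Ro}. Let $\Gamma$ be the trivial group or the circle,
acting on a symplectic manifold $X$, and let $g$ commute with $\Gamma$. Two
periodic points of $g$ are \emph{equivalent} if they lie on one orbit of the
group generated by $g$ and $\Gamma$. A periodic point $z$ is \emph{regular} if
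$\ker(Dg^b_z-\id)=T_z(\Gamma z)$ for every period $b$. For trivial $\Gamma$
this is strong non-degeneracy. We consider two Baire spaces of families $g_p$,
$p\in P$.
\begin{itemize}
\item[(a)] $X=M$, the group $\Gamma$ is trivial, $P=S$, and the space is
$C^\infty(S,\Ham)$.
\item[(b)] $X=\C^n$, and $\Gamma=\{\gamma_t\mid t\in\R/\Z\}$ acts unitarily and
commutes with a linear symplectic map $A$. The parameter $p=(s,\tau)$ ranges
over the product of a closed ball in $\R^d$ and $\R/\Z$, and
$g_p=\gamma_\tau Ag_{Q_s}$. Here $Q$ ranges over the smooth families of
$\Gamma$-invariant functions on a closed ball with small first and second
derivatives. Only interior parameters, and orbits staying in the interior of
the domain, are considered.
\end{itemize}
In both cases $g_p$ preserves the moment map $\mu$ of the action, which we take
to be zero in case (a).

\begin{Lemma}
\label{lem:trans}
In both cases there is a residual set of families such that each $g_p$ has at
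most $\dim P$ inequivalent irregular periodic points.
\end{Lemma}

\begin{proof}
Let $z$ be a periodic point of $g=g_p$. Let $H$ be its stabilizer and $X_H$ the
manifold of points with stabilizer $H$. Let $i$ be the first return time of $z$
to $\Gamma z$. Then $g^i(z)=\gamma z$ for some $\gamma\in\Gamma$ of finite
order. The data $(H,i,\gamma)$ range over a countable set.

The derivative $D$ of $\gamma^{-1}g^i$ at $z$ lies in the group $G_z$ of linear
symplectic maps which commute with $H$ and fix $T_z(\Gamma z)$ pointwise. If
$z$ is irregular, then
\begin{equation}
\label{eq:irreg}
\ker(D^b-\id)\neq T_z(\Gamma z)
\end{equation}
for some $b\geq1$. The group $G_z$ is connected. Indeed, it is a product of
possibly indefinite unitary groups, symplectic groups and, when $\Gamma z$ is a
circle, the stabilizer of a vector in a symplectic group. It contains elements
violating \eqref{eq:irreg} for all $b$: take a shear along $T_z(\Gamma z)$
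times a generic rotation. Hence, for each $b$, condition \eqref{eq:irreg}
defines an algebraic subset of $G_z$ of positive codimension.

The map $\gamma^{-1}g^i$ preserves $X_H$ and $\mu$. So the condition
$\gamma^{-1}g^i(z)=z$ consists of $\dim(X_H/\Gamma)$ equations for a point of
$X_H/\Gamma$. Let us compose $g$ with the flows of invariant Hamiltonians
supported near $\Gamma z$. By the slice theorem, such a Hamiltonian is an
arbitrary $H$-invariant function on a slice. Therefore the Hamiltonian vectors
at $z$ fill $T_zX_H\cap\ker d\mu$, and the Hamiltonians with a critical point
at $z$ give the entire Lie algebra of $G_z$. Thus these perturbations make the
equations transverse and vary $D$ submersively along their solutions.
Inequivalent points can be perturbed independently.

Now fix a family and a configuration of $\dim P+1$ inequivalent periodic points
of one of its members. By the above, there is a perturbation depending on
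$c\in\R^q$ such that the nearby solutions, consisting of $c$, $p$ and a
configuration modulo $\Gamma$, form a manifold of dimension $q+\dim P$. The
solutions with \eqref{eq:irreg} at all $\dim P+1$ points lie in a countable
union of submanifolds of dimension less than $q$. So they are absent for almost
every small $c$. The same perturbation works for all nearby families. For fixed
exponents $b$, the absence of such solutions in a compact set of configurations
is an open condition. By second countability, countably many of these local
conditions suffice, and the lemma follows from Baire's theorem.
\end{proof}

\subsection{Irrational points: Proof of Proposition \ref{prop:irrational}}
We use two results from the literature.

A \emph{symplectically degenerate maximum} is an isolated capped orbit with
$\Delta(\bar x)=0$ and $\HF_n(\bar x)\neq0$. A Hamiltonian diffeomorphism with
such an orbit has infinitely many contractible periodic points. This is
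\cite[Theorem 1.18]{GG:ai} for rational weakly monotone manifolds; see
\cite{He} and \cite[Theorem 1.17]{BSWX} for the general case.

Next, let $M$ be monotone and let $H$ have finitely many contractible
one-periodic orbits. For a non-zero homogeneous class $v\in\HQ_*(M)$, the
spectral invariant $c_v(H)$ is the action of a capped orbit with non-zero local
Floer homology in degree $\deg v-n$. If $u\in H_{*<2n}(M)$ and $u*v\neq0$, then
the Ljusternik--Schnirelman inequality is strict:
\begin{equation}
\label{eq:LS}
c_{u*v}(H)<c_v(H).
\end{equation}
See \cite[Section 6]{GG:ai} and \cite{CGG}. Our use of \eqref{eq:LS} is modeled
on these papers.

\begin{proof}[Proof of Proposition \ref{prop:irrational}]
When $N=\infty$, the set $\Per(\varphi)$ is never finite \cite{He}. So let
$N<\infty$, and assume that all essential points have rational mean index.
After passing to an iterate, all points of $\Per(\varphi)$ are contractible
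fixed points, and the mean indices of the essential points $x_1,\dots,x_q$ lie
in $2N\Z$. Let $H$ generate $\varphi$. Choose cappings with
$\Delta(\bar x_i)=0$, and let $a_i$ be the action of $\bar x_i$.

Suppose that $N\geq n$. Since $\HF_n(H)\neq0$, some capped orbit has non-zero
local Floer homology in degree $n$. By (LF1), its mean index lies in $[0,2n]$.
If the mean index is $0$, the orbit is a symplectically degenerate maximum.
Otherwise it equals $2N=2n$. After recapping, we then get an orbit with mean
index $0$ and non-zero homology in degree $-n$. This is a symplectically
degenerate maximum of $\varphi^{-1}$. In both cases $\Per(\varphi)$ is
infinite, a contradiction.

Now let $M$ and $u$ be as in Theorem~\ref{thm:monotone}, and set
$\lambda_0=\lambda N$. Consider the spectral invariants of the powers $u^\ell$,
with $u^0=[M]$, for the $k$th iterate of $H$ and $0\leq\ell\leq q(2n+1)$. Each
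is the action of some $\bar x_i^k$, recapped. Hence it has the form
$ka_{i_\ell}-j_\ell\lambda_0$ with $j_\ell\in\Z$, and the corresponding mean
index is $-2Nj_\ell$. The orbit has local homology in degree $n-\ell e$, so
(LF1) gives
\begin{equation}
\label{eq:j}
\ell e-2n\leq 2Nj_\ell\leq \ell e.
\end{equation}
In particular, the $j_\ell$ are bounded independently of $k$. By
\eqref{eq:LS}, the numbers $ka_{i_\ell}-j_\ell\lambda_0$ strictly decrease.
Hence, for large $k$, the sequence $a_{i_\ell}$ is non-increasing. It takes at
most $q$ values, and so it is constant on an interval $[\ell,\ell+b]$ with
$b=2n+1$. On this interval the integers $j_\ell$ strictly increase. By
\eqref{eq:j},
\[
2Nb\leq 2N(j_{\ell+b}-j_\ell)\leq be+2n.
\]
This is impossible, because $e<2N$ and $b>2n$.
\end{proof}

\subsection{An approximate circle symmetry}
\label{sec:symmetry}
Let $x$ be an essential irrational periodic point of $\varphi$, of minimal
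period $l$. Fix a Darboux chart centered at $x$, and write $f=\varphi^l$ in this
chart. Choose $j$ such that $0$ is an isolated fixed point of $f^j$ with
non-zero local Floer homology. Let $A$ be the derivative of $f$ at $0$. All
balls below are so small that the finitely many iterates we use are defined on
them.

Let $E$ be the elliptic part of $A$. It acts as $\sigma/|\sigma|$ on the
generalized eigenspace of each eigenvalue $\sigma$. The closure of the group
generated by $E$ is a compact abelian group $G$ commuting with $A$. After a
linear change of the chart, $G\subset U(n)$.

Let $\rho\colon\mathrm{Sp}(2n)\to S^1$ be the map from \cite{SZ} which defines
the mean index, so that $\rho(A)=e^{\pi\sqrt{-1}\Delta}$. Write $A=EA_+$. Along
the path $EA_+^t$ the arguments of the eigenvalues do not change. So $\rho$
takes finitely many values on this path and is constant. Thus
$\det_\C E=\rho(A)$ has infinite order, and $\det_\C$ is non-trivial on the
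identity component of $G$. Hence this component contains a circle
$\Gamma=\{\gamma_t\}$ with
\begin{equation}
\label{eq:Maslov}
\nu:=\deg\big(t\mapsto{\det}_\C\,\gamma_t\big)\neq0.
\end{equation}

Every $\gamma_t$ is a limit of powers of $E^j$. It therefore acts on the
generalized eigenspace of $A^j$ with eigenvalue $\sigma$ as a scalar
$e^{2\pi\sqrt{-1}\,w(\sigma)t}$. For the same reason, $w$ extends to a
homomorphism to $\Z$ from the group generated by the eigenvalues of $A^j$, and
$w(\bar\sigma)=-w(\sigma)$. Let $V_0\subset\C^n$ be the fixed subspace of
$\Gamma$. Since $w(1)=0$,
\begin{equation}
\label{eq:invertible}
A^j-\id \text{ is invertible on } V_0^\perp.
\end{equation}

At a single fixed point, it is classical that $f$ formally commutes with such a
circle action; see, e.g., \cite{Ta}. We need this along the entire fixed point
set of a nearby family. That set may be very singular, and $0$ need not persist
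as a fixed point. A bar will denote the average over $\Gamma$.

\begin{Lemma}
\label{lem:normal}
Fix $d\geq0$, $L\geq3$ and $\eta>0$. There are arbitrarily small balls $B$
centered at $0$ and, for each of them, a $C^5$-neighborhood of $f$ with the
following property. Let $f_s$ be a smooth family of symplectic maps in this
neighborhood, with $s$ in an open subset of $\R^d$. Then there are Darboux
coordinates on $B$, depending smoothly on $s$ and $\eta$-close in $C^1$ to the
original ones, in which $f_s=Ag_{Q_s}$ with $\|D^2Q_s\|<\eta$ and
\begin{equation}
\label{eq:flat}
|D^a(Q-\bar Q)|\leq C|\epsilon|^{L-a},\qquad 0\leq a<L.
\end{equation}
Here $\epsilon=f_s^j(z)-z$ is computed in the original coordinates and regarded
as a function of $s$ and the midpoint of $z$. The derivatives are taken in all
variables. The estimate holds where $\epsilon$ is small, locally uniformly in
$s$, and $C$ depends on the family. By shrinking the neighborhood, the
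displacement of the origin under the change of coordinates and under $f_s$ can
be made arbitrarily small.
\end{Lemma}

\begin{proof}
\emph{Step 1: Additional parameters.} Let $P=(s,b_1,\dots,b_j)$, where the
$b_i\in\C^n$ are small. Set
\[
\phi(P,z)=\big((s,b_2,\dots,b_j,b_1),\,f_s(z)+b_1\big),\qquad \Phi=\phi^j.
\]
Then $\Phi(P,z)=(P,F_P(z))$, where $F_P$ is symplectic and close to $f^j$. Let
$\CF$ be the fixed point set of $\Phi$. It is invariant under $\phi$. The point
with $b_1=\dots=b_{j-1}=0$ and $b_j=z-f_s^j(z)$ belongs to $\CF$. Hence
\begin{equation}
\label{eq:dist}
\operatorname{dist}\big((s,0,z),\CF\big)\leq|f^j_s(z)-z|.
\end{equation}

\emph{Step 2: Weights of jets.} Let $\Sigma$ be the finite set of products of
at most $L$ eigenvalues of $A^j$, including the empty product. Surround its
points by disjoint discs $D_\sigma$ of the same radius. Take the radius so small
that $D_\sigma\cdot D_{\sigma'}$ meets $D_{\sigma''}$ only if
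$\sigma''=\sigma\sigma'$.

For a real matrix $Z$ close to $A^j$, let $\chi_Z$ be the characteristic
polynomial of the operator $u\mapsto u\circ(\id\oplus Z)$ on polynomials of
degree at most $L$ in $(P,z)$. Its roots lie in the discs. For $p=(P,z)$, set
$Z_p=DF_P(z)$. We may assume that $Z_p$ is close to $A^j$ everywhere.

For $p\in\CF$, let $J_p$ be the algebra of $L$-jets at $p$ of complex-valued
functions of $(P,z)$. The automorphism $\Phi^*$ of $J_p$ is block triangular,
with characteristic polynomial $\chi_{Z_p}$. We say that a jet has
\emph{weight} $k$ if it lies in the sum of the generalized eigenspaces with
eigenvalues in the discs $D_\sigma$ with $w(\sigma)=k$. Weights have the
following properties.
\begin{itemize}
\item By the choice of the discs, they add under products. They also add under
the Poisson bracket in $z$, which takes values in $(L-1)$-jets.
\item They change sign under complex conjugation.
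\item Functions of $P$ have weight zero, and jets of non-zero weight vanish at
$p$.
\item The map $\phi^*\colon J_{\phi(p)}\to J_p$ preserves them, since $\phi$
commutes with $\Phi$.
\end{itemize}

\emph{Step 3: Weight components are jets of smooth functions.} We claim that,
for every smooth function $u$ and every $k$, there is a smooth function $u_k$
whose jet at each $p\in\CF$ is the weight $k$ component of the jet of $u$. The
formula below is akin to the interpolation of iterates in \cite{GV}.

Let $\psi$ be equal to $1$ on the discs with $w(\sigma)=k$ and to $0$ on the
other discs. Let $R_Z(\lambda)=\sum_iR_i(Z)\lambda^i$ be the Hermite
interpolation polynomial of degree less than $(L+1)\deg\chi_Z$ for which
$(\psi-R_Z)/\chi_Z^{L+1}$ is holomorphic on the discs. By Hermite's integral
formula, it depends analytically on $Z$. Set
\begin{equation}
\label{eq:interp}
u_k(p)=\sum_iR_i(Z_p)\,u\big(\Phi^i(p)\big).
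\end{equation}

Fix $p_0\in\CF$, and write $Z=Z_p$ and $Z_0=Z_{p_0}$. Modulo $\chi_{Z_0}$, the
difference $R_Z-R_{Z_0}$ equals $(\chi_Z-\chi_{Z_0})^{L+1}$ times a holomorphic
function depending smoothly on $Z$. Therefore
\[
R_Z-R_{Z_0}=\chi_{Z_0}\,T_Z+O\big(|p-p_0|^{L+1}\big)
\]
for a polynomial $T_Z$ whose coefficients are smooth in $Z$. By the
Cayley--Hamilton theorem, $\chi_{Z_0}(\Phi^*)u$ and its pull-backs by the
iterates of $\Phi$ are $O(|p-p_0|^{L+1})$. So $u_k$ has the same $L$-jet at
$p_0$ as $R_{Z_0}(\Phi^*)u$. On $J_{p_0}$ we have
$R_{Z_0}(\Phi^*)=\psi(\Phi^*)$, which is the projection to weight $k$. This
proves the claim.

\emph{Step 4: Coordinates.} Choose unitary coordinates $z_1,\dots,z_n$ with
$z_a\circ\gamma_t=e^{2\pi\sqrt{-1}\,k_at}z_a$, and set $\zeta_a=(z_a)_{k_a}$. If
$F_P=f^j$, then $\zeta=(\zeta_1,\dots,\zeta_n)$ fixes the origin and is tangent
to the identity there. So $\zeta$ is a chart on a small ball whenever $F_P$ is
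close to $f^j$. Let $\Gamma$ act linearly in this chart.

By Step 2, in the coordinates $(P,\zeta)$, the set $\CF$ lies in
$\{\zeta\in V_0\}$, and the weights of jets at points of $\CF$ are their weights
under $\Gamma$. Consequently, $\phi$ commutes with $\Gamma$ to order $L$ along
$\CF$. Likewise, the symplectic form $\omega_P$, written in the chart $\zeta$,
is $\Gamma$-invariant to order $L-1$ along $\CF$. Here and below, orders of
vanishing refer to all variables.

Let $\alpha=\omega_P-\bar\omega_P$, and let $Y$ be the vector field generating
$\Gamma$. Since $\alpha$ is closed and has zero average,
\[
\alpha=d\Big(i_Y\int_0^1t\,\gamma_t^*\alpha\,dt\Big).
\]
This primitive vanishes to order $L-1$ along $\CF$. With it, Moser's method
gives a change of coordinates which turns $\omega_P$ into $\bar\omega_P$ and is
the identity to order $L-1$ along $\CF$. A second application of Moser's
method, with the radial primitive, gives an equivariant change which turns
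$\bar\omega_P$ into the standard form. In the resulting Darboux charts, $\CF$
still lies over $V_0$, and $\phi$ commutes with $\Gamma$ to order $L-1$ along
$\CF$.

Formula \eqref{eq:interp} involves only first derivatives of $F_P$, whatever
$L$ is. The two Moser steps involve only one more derivative. Hence the final
chart depends continuously in $C^1$ on $F_P$ in $C^5$. For $F_P=f^j$, it fixes
the origin and is tangent to the identity there. This gives the ball $B$, the
neighborhood of $f$, and all the smallness assertions of the lemma.

\emph{Step 5: The estimate.} In the new charts, write the second component of
$\phi$ as $Ag_{Q_P}$. The maps $g_{Q_P}$ and $g_{Q_P\circ\gamma_t}$ agree to
order $L-1$ along $\CF$. The midpoints of the points of $\CF$ lie in $V_0$, and
at these midpoints the gradients of $Q_P$ and $Q_P\circ\gamma_t$ agree to order
$L-1$. In addition, $Q_P\circ\gamma_t-Q_P$ vanishes on $V_0$ for all $P$. So
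$Q-\bar Q$ vanishes to order at least $L-1$ at these midpoints. Now set
$b_1=\dots=b_j=0$. Then the source and target charts coincide, and
\eqref{eq:flat} follows from Taylor's formula and \eqref{eq:dist}.
\end{proof}

\subsection{Creating periodic orbits: Proof of Theorem \ref{thm:local}}
We keep the notation of Section~\ref{sec:symmetry}. The mechanism in Step 2
below is in the spirit of bifurcation theorems based on a jump of the Morse
index, such as \cite{FR}.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Lemma~\ref{lem:normal} with $L=r+2$ and small $\eta$. Take $B$ so small
that $0$ is the only fixed point of $f^j$ in its closure, and that $B$ is
displaced from itself by $\varphi,\dots,\varphi^{l-1}$. Choose $\CW$ so that,
for $\varphi_s\in\CW$ and $f_s=\varphi_s^l$, the following hold.
\begin{itemize}
\item The displacement property persists, and Lemma~\ref{lem:normal} applies.
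\item Property (LF2) applies to $f^j$ and $f_s^j$.
\item The function $|\epsilon|$ is bounded away from zero outside a much smaller
ball, whose first $j$ iterates stay well inside $B$.
\end{itemize}
We work in the coordinates of the lemma, for $s$ in a closed ball $K'$ which
contains $K$ in its interior and on which $\varphi_s\in\CW$.

\emph{Step 1: The perturbation.} Let $\delta>0$ be small. By
Lemma~\ref{lem:trans}(b), there is an invariant $Q'$ with
$\|Q'-\bar Q\|_{C^L}\leq\delta^L$ such that the maps $f'_s=Ag_{Q'_s}$ have the
following property:
\begin{equation}
\label{eq:generic}
\text{each $\gamma_\tau f'_s$ has finitely many inequivalent irregular
periodic points.}
\end{equation}
Let $\vartheta$ be a cut-off function supported in the interior of $K'$ and
equal to $1$ near $K$. Let $\beta$ be a cut-off function on $\C^n$, equal to $1$
on the unit ball and supported in the ball of radius $2$. Set
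\[
\tilde Q=Q+\vartheta(s)\,\beta(\epsilon/\delta)\,(Q'-Q),\qquad
\tilde f_s=Ag_{\tilde Q_s}.
\]
By \eqref{eq:flat},
\[
\|\tilde Q-Q\|_{C^{r+1}}=O(\delta),\qquad \|\tilde Q-Q\|_{C^1}=O(\delta^2).
\]
The map $f_s^{-1}\tilde f_s$ is symplectically isotopic to the identity with
compact support in $B$. It thus extends to a Hamiltonian diffeomorphism of $M$.
Set $\tilde\varphi_s=\varphi_s\circ f_s^{-1}\tilde f_s$. This family converges
to $\varphi_s$ in $C^r$ as $\delta\to0$, and $\tilde\varphi_s^l=\tilde f_s$ on
$B$.

Fix $s\in K$ and drop it from the notation. Let $C$ be the fixed point set of
$\tilde f^j$ in $B$. It is compact and $\tilde f$-invariant. On $C$ we have
$\epsilon=O(\delta^2)$. Hence, for small $\delta$, the maps $\tilde f$ and $f'$
coincide near $C$.

Moreover, $C\subset V_0$. Indeed, if $y\in C$, then $y$ and $\gamma_ty$ are both
fixed by $(f')^j$, and their difference lies in $V_0^\perp$. The derivative of
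$(f')^j$ is close to $A^j$, so the difference is zero by \eqref{eq:invertible}.
Therefore $\tilde f=f'$ on a $\Gamma$-invariant open neighborhood $U$ of $C$.

\emph{Step 2: The map $f'$ has infinitely many inequivalent regular periodic
points with orbits in $U$.} Assume the contrary. By \eqref{eq:generic} with
$\tau=0$, the periodic orbits of $f'$ in $U$ then form finitely many
$\Gamma$-orbits. In particular, $C$ is finite. By (LF2), some $y\in C$ has
non-zero local Floer homology as a fixed point of $F:=(f')^j$. Choose a ball
$U_y$ centered at $y$ whose first $j$ iterates lie in $U$, and which meets none
of these finitely many $\Gamma$-orbits other than $\{y\}$. This ball is
$\Gamma$-invariant, since $y\in V_0$.

Suppose that $t$ is rational and $z\in U_y$ is fixed by $\gamma_tF$. Then
$F(z)=\gamma_{-t}z$, so $z$ is a periodic point of $f'$ with orbit in $U$. Thus
\begin{equation}
\label{eq:rational}
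\text{for $t\in\Q$, the only fixed point of $\gamma_tF$ in $U_y$ is $y$.}
\end{equation}

We claim that $y$ is an isolated fixed point of $\gamma_tF$ for every real $t$.
Note that $\gamma_tF=(\gamma_{t/j}f')^j$. If $y$ is not isolated, then
$\gamma_{t/j}f'$ has infinitely many inequivalent $j$-periodic points in $U_y$.
By \eqref{eq:generic}, one of them, $z\neq y$, is regular. It does not lie in
$V_0$, for otherwise it would be fixed by $F$, contrary to \eqref{eq:rational}.
So $\Gamma z$ is a circle to which (W) applies. Hence $\gamma_{t'}F$ has a fixed
point near $\Gamma z$ for all $t'$ close to $t$. For rational $t'$ this
contradicts \eqref{eq:rational}, and the claim follows.

Fix a local Hamiltonian isotopy $F_v$, $v\in[0,1]$, from the identity to $F$
which fixes $y$. Let $\CH_*(t)$ be the local Floer homology at $y$ of the
isotopy $\gamma_{vt}F_v$. By the claim, it is defined for all $t\in\R$. By
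(LF2) and \eqref{eq:rational}, we have $\CH_*(t')\cong\CH_*(t)$ for all rational
$t'$ sufficiently close to any given $t$. Since the rationals are dense,
$\CH_*(t)$ is locally constant, and hence constant. Together with (LF3), this
gives
\[
\CH_*(0)\cong\CH_*(1)\cong\CH_{*\pm2\nu}(0).
\]
But $\CH_*(0)$ is non-zero and finite-dimensional, and $\nu\neq0$ by
\eqref{eq:Maslov}. This contradiction completes Step 2.

\emph{Step 3: Persistence.} Given $m$, choose $m$ inequivalent regular periodic
points as in Step 2. Their $\Gamma$-orbits are disjoint, and $\tilde f=f'$ along
their trajectories. By (W), every Hamiltonian diffeomorphism $C^1$-close to
$\tilde\varphi_s$ has a periodic point near each of these $\Gamma$-orbits. The
corresponding trajectories stay close to the trajectory of $x$. So they are
homotopic to its iterates, and the points belong to $\Per$. Thus
$\tilde\varphi_s\in\CU_m$.
\end{proof}

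\subsection{Generic families: Proofs of Theorems \ref{thm:N} and
\ref{thm:monotone} and Corollary \ref{cor:open}}

\begin{proof}[Proof of Theorems \ref{thm:N} and \ref{thm:monotone}]
Fix $m$. Since $S$ is compact, the families contained in $\CU_m$ form an open
set. To prove that this set is dense, it suffices to approximate in $C^r$, for
any $r\geq5$, a family $\varphi_s$ satisfying Lemma~\ref{lem:trans}(a).

If $\Per(\varphi_s)$ is infinite, then it contains infinitely many strongly
non-degenerate orbits, and hence $\varphi_s\in\CU_m$. So, for each $s$ in the
compact set $\{s\mid\varphi_s\notin\CU_m\}$, the set $\Per(\varphi_s)$ is
finite. By Proposition~\ref{prop:irrational}, Theorem~\ref{thm:local} applies to
$\varphi_s$ for every such $s$. We can therefore cover $S$ by compact sets
$K_0,K_1,\dots,K_q$ with the following properties. On $K_0$ we have
$\varphi_s\in\CU_m$. For $i\geq1$, the set $K_i$ is a coordinate ball on which
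$\varphi_s\in\CW_i$, where $\CW_i$ is a neighborhood given by
Theorem~\ref{thm:local}.

Apply Theorem~\ref{thm:local} to $K_1,\dots,K_q$ in turn. The conditions
$\varphi_s\in\CW_i$ on $K_i$, and the conditions $\varphi_s\in\CU_m$ on the sets
already treated, are open in the $C^r$-topology. They survive if each
perturbation is small enough. After $q$ steps we obtain a family contained in
$\CU_m$ and as $C^r$-close to $\varphi_s$ as we wish.

Now intersect these open dense sets over all $m$, and intersect the result with
the residual set from Lemma~\ref{lem:trans}(a). Every member of a family in the
intersection has infinitely many periodic orbits. All but at most $\dim S$ of
them are strongly non-degenerate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
A map with infinitely many strongly non-degenerate periodic orbits lies in
$\CO$. So density follows from Theorem~\ref{thm:monotone} and
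Example~\ref{ex:monotone}. Openness follows from the compactness of $S$.

Let $\varphi\in\CO$, and let $\varphi^k$ be the iterate from the definition of
$\CO$. If $\varphi^k$ has infinitely many contractible fixed points, the growth
bound is trivial. Otherwise we use \cite[Theorem A]{Sh}. It states that, on a
closed monotone manifold with semisimple even quantum homology over $\Q$, a
Hamiltonian diffeomorphism with finitely many contractible fixed points, whose
local Floer homology has total dimension greater than $\dim H_*(M;\Q)$, has a
simple contractible $p$-periodic point for every large prime $p$. Applying this
to $\varphi^k$ and using the prime number theorem, we obtain the bound.

Finally, $\Ham(M,\omega)$ is locally contractible \cite{On}. Every sphere in it
can be smoothed and then approximated by a sphere in $\CO$. The same applies to
a disc with boundary in $\CO$, after making it constant in the radial direction
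near the boundary and doubling it. As $\CO$ is open, the inclusion is bijective
on all homotopy groups.
\end{proof}

\subsection{Discussion}
\label{sec:discussion}
The proof shows that the conclusion of Theorem~\ref{thm:N} holds for every
closed symplectic manifold which satisfies the conclusion of
Proposition~\ref{prop:irrational}. Thus our conjecture would follow if one could
rule out maps with finitely many periodic points whose essential points all have
rational mean index. We have not been able to do this in general. In particular,
our theorems say nothing when $N=1$ and $n>1$, or for non-monotone manifolds
with $N<n$. For a single generic map, the results of \cite{BSWX,Su} cover more
manifolds than ours.

The local argument cannot close this gap. A hyperbolic point is essential and
has integer mean index, and no small perturbation creates periodic orbits
confined to its neighborhood. So an extension to all manifolds has to deal
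globally with maps having finitely many periodic points, all of them hyperbolic.
Obstructions to the existence of such maps are given in \cite{BSWX,Su}.

\begin{Remark}
Theorem~\ref{thm:local} can be compared with the strong closing lemma of
\c{C}ineli and Seyfaddini \cite{CS}. For a single map which is recurrent in the
spectral norm, such as a pseudo-rotation of $\CP^n$, they create a periodic
orbit through any prescribed open set. Our orbits appear only near one periodic
point. On the other hand, our hypothesis is local, and the orbits are created at
all parameters at once.
\end{Remark}

\end{document}
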